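\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Ltwo}[1]{\lVert#1\rVert_{L^2}}
\newcommand{\Lfour}[1]{\lVert#1\rVert_{L^4}}

\title[Regularity of asymptotic entropy]{Regularity of asymptotic entropy on linear groups over global fields}
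\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60B15, 20F69, 28A80}
\keywords{Asymptotic entropy, solvable group, Zygmund class, self-similar measure}

\begin{document}

\begin{abstract}
Let $S$ be a finite set of invertible matrices over a global field, and let $h(p)$ be the asymptotic entropy of the random walk driven by a positive probability vector $p$ on $S$. We prove that $h$ is locally in the Zygmund class, and so is H\"older continuous with every exponent less than $1$. Nothing is assumed about the group generated by $S$; in particular, all polycyclic groups are covered. The exponent is optimal, and over larger fields $h$ need not be H\"older continuous. For triangular matrices we show that $h$ is continuously differentiable outside finitely many explicit hyperplanes, and on solvable Baumslag--Solitar groups and the groups $\Z^d\rtimes\Z$ it is locally Lipschitz. We deduce regularity in the weights for the dimension of self-similar measures with algebraic ratios and arbitrary overlaps. The main step bounds the failure of additivity of entropy by the failure of multiplicativity of matrix norms.
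\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and main results}
How asymptotic entropy depends on the step distribution is a basic problem about random walks on groups; see \cite{EK,GL}. It is well understood in the presence of hyperbolicity, and much less so for amenable groups. Here we determine the optimal H\"older--Zygmund regularity in the class of linear groups over global fields, which contains all polycyclic groups.

Let $S$ be a finite subset of a group. Write $\Delta$ for the set of probability vectors $p=(p_s)_{s\in S}$ with positive entries, and $\Delta_\kappa$ for the subset where all entries are at least $\kappa>0$. For $p\in\Delta$, let $g_1,g_2,\ldots$ be independent with law $p$, and let $H_n(p)$ be the Shannon entropy of $Z_n=g_1\cdots g_n$. The \emph{asymptotic entropy}, introduced by Avez \cite{Avez}, is
\[
h(p)=\lim_{n\to\infty}\frac{H_n(p)}{n}=\inf_{n\ge1}\frac{H_n(p)}{n}.
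\]
It vanishes exactly when the Poisson boundary is trivial \cite{KV}. Each $H_n$ is smooth on $\Delta$, but the definition gives only upper semicontinuity of $h$.

For hyperbolic groups, Erschler and Kaimanovich \cite{EK} proved that $h$ is continuous. Ledrappier \cite{Led} showed that it is Lipschitz, Mathieu \cite{Mat} that it is differentiable, and Gou\"ezel \cite{Gou} that it is analytic. Mathieu and Sisto \cite{MS} obtained Lipschitz continuity and differentiability for acylindrically hyperbolic groups. These proofs rely on negative curvature.

More recently, Silva \cite{Sil1,Sil2} established continuity for classes of wreath products, free solvable groups and linear groups. The Poisson boundaries of polycyclic groups, of solvable Baumslag--Solitar groups and of subgroups of $\GL_d(\Q)$ have been described \cite{Kai91,Kai00,BS}, but to our knowledge no general modulus of continuity for $h$ was known on these groups.

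Our main result provides one. Recall that a \emph{global field} is a finite extension of $\Q$ or of $\mathbb{F}_q(t)$. For $x>0$ put $L(x)=\log(e+1/x)$.

\begin{theorem}\label{thm:main}
Let $F$ be a global field, let $S\subset\GL_d(F)$ be finite, and let $\kappa>0$. There is $C>0$ such that for all distinct $p,q\in\Delta_\kappa$ and all $n\ge1$,
\begin{gather}
\bigl|h(p)+h(q)-2h(\tfrac{p+q}{2})\bigr|\le C|p-q|,\label{eq:zyg}\\
|h(p)-h(q)|\le C|p-q|\,L(|p-q|),\label{eq:loglip}\\
0\le H_n(p)-nh(p)\le C\sqrt n.\label{eq:rate}
\end{gather}
\end{theorem}

Inequality \eqref{eq:zyg} says that $h$ is locally in the Zygmund class. For triangular matrices we can locate the possible singularities.

\begin{definition}\label{def:res}
Suppose that $S\subset\GL_d(F)$ consists of upper triangular matrices, with diagonal entries $\chi_1,\ldots,\chi_d$. For a place $v$ of $F$ and $I\subset\{1,\ldots,d\}$, set $\phi_{v,I}=\sum_{i\in I}\log|\chi_i|_v$. Let $\cF$ be the finite set of those differences $\phi_{v,I}-\phi_{v,I'}$, with $|I|=|I'|$, which do not vanish identically on $S$. The \emph{drift} of a function $\phi$ on $S$ is $\bar\phi(p)=\sum_sp_s\phi(s)$, and the \emph{resonant set} is
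\[
\cR=\{p\in\Delta\colon \bar\phi(p)=0\text{ for some }\phi\in\cF\}.
\]
It is a finite union of hyperplane sections of $\Delta$, possibly empty.
\end{definition}

\begin{theorem}\label{thm:tri}
Let $S$ be a finite set of invertible upper triangular matrices over a global field.
\begin{enumerate}
\item[(i)] The function $h$ is continuously differentiable on $\Delta\setminus\cR$. For each compact convex $Q\subset\Delta\setminus\cR$ there is $C>0$ such that for distinct $p,q\in Q$ and $n\ge1$,
\[
|\nabla h(p)-\nabla h(q)|\le C|p-q|\,L(|p-q|)^2,\qquad H_n(p)-nh(p)\le C\log(2n).
\]
\item[(ii)] If all the functions $\log|\chi_i|_v$ on $S$ are real multiples of one of them, then $h$ is Lipschitz on $\Delta_\kappa$ for every $\kappa>0$.
\end{enumerate}
\end{theorem}

The following remarks concern the limits of these statements.

\begin{remark}\label{rmk:sharp}
The bounds \eqref{eq:zyg} and \eqref{eq:rate} are optimal, and $h$ can have a corner on $\cR$. Let $S$ consist of the four maps $x\mapsto2^\sigma x+b$ with $\sigma=\pm1$ and $b\in\{0,1\}$, viewed in $\GL_2(\Q)$. Let $p_\theta$ give them weights $(1+\sigma\theta)/4$. With $\Sigma_j=\sigma_1+\cdots+\sigma_j$,
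\[
Z_n(x)=2^{\Sigma_n}x+\sum_{j=1}^nb_j2^{\Sigma_{j-1}}.
\]
Condition on all the signs, and on those $b_j$ for which the level $\Sigma_{j-1}$ was visited earlier. The remaining bits are independent and fair, and $Z_n$ determines them. Hence
\begin{equation}\label{eq:range}
H_n(p_\theta)\ge\log2\cdot\E\,\#\{\Sigma_0,\ldots,\Sigma_{n-1}\}.
\end{equation}
This is at least $\log2\cdot\E|\Sigma_n|$, so $h(p_\theta)\ge|\theta|\log2$ and $H_n(p_0)\ge c\sqrt n$. On the other hand, $Z_n(0)\in2^{-M}\Z\cap[0,n2^M]$ with $M=\max_{j\le n}|\Sigma_j|$. Thus $H_n(p_0)=O(\sqrt n)$ and $h(p_0)=0$.
\end{remark}

\begin{remark}
The assumption on the field cannot be dropped. Over $\mathbb{F}_2(u,w)$ consider the maps $x\mapsto rx+b$, where $b\in\mathbb{F}_2$ is uniform and, independently, $r=u^{\pm1}$ with probabilities $(1\pm\theta)/4$ and $r=w^{\pm1}$ with probabilities $1/4$. This is a walk on the lamplighter group over $\Z^2$, and $h(p_0)=0$ by \cite[Section 6]{KV}. The projection to $\Z^2$ is at the origin at time $n$ with probability at most $\min\{C/n,e^{-c\theta^2n}\}$. So it escapes with probability at least $c/L(|\theta|)$. The argument for \eqref{eq:range} gives $h(p_\theta)\ge c'/L(|\theta|)$, and $h$ is not H\"older continuous.
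\end{remark}

\begin{remark}
We do not know whether the logarithm in \eqref{eq:loglip} can always be removed. Theorem~\ref{thm:tri} removes it only in the cases stated there.
\end{remark}

\subsection{Applications}
We first spell out the consequences for some familiar solvable groups.

\begin{corollary}
The bounds \eqref{eq:zyg}--\eqref{eq:rate} hold for every finite subset of a virtually polycyclic group. Moreover, $h$ is locally Lipschitz for every finite subset of a solvable Baumslag--Solitar group $BS(1,m)$, $m\ge2$, of a group $\Z^d\rtimes_A\Z$, or of a lamplighter group $(\Z/q\Z)\wr\Z$ with $q$ prime.
\end{corollary}

\begin{proof}
Polycyclic groups embed in some $\GL_d(\Z)$ by \cite{Aus}, and inducing the representation extends this to virtually polycyclic groups. So Theorem~\ref{thm:main} applies.

The group $BS(1,m)$ consists of affine maps $x\mapsto m^nx+b$ over $\Q$, and the lamplighter group of affine maps $x\mapsto t^nx+b$ over $\mathbb{F}_q(t)$. The group $\Z^d\rtimes_A\Z$ embeds by
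\[
(b,n)\mapsto\begin{pmatrix}A^n&b\\0&1\end{pmatrix}\oplus\begin{pmatrix}1&n\\0&1\end{pmatrix},
\]
which is triangularizable over a number field. In all three cases each $\log|\chi_i|_v$ is a multiple of $n$, so Theorem~\ref{thm:tri}(ii) applies.
\end{proof}

Next let $S=\{\varphi_i(x)=r_ix+t_i\}$ be a finite set of contracting similarities of $\R$, and let $\mu_p=\sum_ip_i\varphi_i\mu_p$ be the self-similar measure. By the recent solution of the exact overlaps conjecture \cite{OAI,KK}, which extends work of Hochman \cite{Hoc},
\begin{equation}\label{eq:dim}
\dim\mu_p=\min\Bigl\{1,\frac{h(p)}{-\sum_ip_i\log|r_i|}\Bigr\}.
\end{equation}
When there are exact overlaps, no closed formula for $h(p)$ is available in general. Our theorems still describe how the dimension varies.

\begin{corollary}\label{cor:dim}
Suppose that the $r_i$ are algebraic; the $t_i$ may be arbitrary real numbers. Then $p\mapsto\dim\mu_p$ satisfies \eqref{eq:loglip}. It is continuously differentiable on the open set $\{p\in\Delta\colon\dim\mu_p<1\}$ outside finitely many hyperplanes. No hyperplanes need to be excluded if the numbers $\log|r_i|$ are commensurable.
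\end{corollary}

\begin{proof}
Let $F$ be the number field generated by the $r_i$, and identify $\sum_iFt_i$ with $F^m$. Sending $rx+t$ to $\left(\begin{smallmatrix}rI_m&t\\0&1\end{smallmatrix}\right)$ embeds the group generated by $S$ in the upper triangular subgroup of $\GL_{m+1}(F)$. The first two claims follow from \eqref{eq:dim} and Theorems \ref{thm:main} and \ref{thm:tri}(i). Each member of $\cF$ is a multiple of some $\log|r|_v$. In the commensurable case $\log|r_i|_v$ is a positive multiple of $\log|r_1|_v$ for all $i$ and $v$. So each member of $\cF$ has constant nonzero sign on $S$, and $\cR=\emptyset$.
\end{proof}

The proof also shows that the Garsia entropy of a Bernoulli convolution with any algebraic parameter, including the reciprocal of a Salem number, is continuously differentiable in the bias.

\subsection{About the proof}
Put $Z_{m,n}=g_{m+1}\cdots g_n$, and let
\[
J_n=-\log\PP(Z_n=a\mid Z_{2n}=g)\Big|_{a=Z_n,\ g=Z_{2n}}
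\]
be the information needed to recover the midpoint of the walk from its endpoint. Its mean is $D_n(p):=2H_n(p)-H_{2n}(p)$. Telescoping gives
\begin{equation}\label{eq:tele}
H_n(p)-nh(p)=\sum_{k\ge0}2^{-k-1}D_{2^kn}(p).
\end{equation}
We show that $D_n$ varies on the scale $n^{-1/2}$ in $p$, with amplitude controlled by $\Ltwo{J_n}$. Bounds for $J_n$ therefore give regularity of $h$. Expressing derivatives as covariances with the score, and controlling them by additivity defects, is the method of Mathieu \cite{Mat} and Mathieu and Sisto \cite{MS}. They apply it to the word and Green metrics, while we apply it to the information itself.

To bound $J_n$, fix a nonempty finite set $V$ of places of $F$ which contains the Archimedean ones, and outside which all entries of all $s^{\pm1}$, $s\in S$, are integral. For $a,b\in\GL_d(F)$ define
\begin{equation}\label{eq:delta}
\delta(a,b)=\sum_{v\in V}\sum_{j=1}^d\log\frac{\norm{\wedge^ja}_v\norm{\wedge^jb}_v}{\norm{\wedge^j(ab)}_v},
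\end{equation}
a sum of nonnegative terms, and set $\delta_n=\delta(Z_n,Z_{n,2n})$.

\begin{theorem}\label{thm:key}
Let $S\subset\GL_d(F)$ be finite. There is $C>0$ such that for all $p\in\Delta$ and $n\ge1$,
\[
\Ltwo{J_n}\le C\bigl(\log(2n)+\Ltwo{\delta_n}\bigr).
\]
\end{theorem}

The reason is that, at each place, $ab$ determines $a$ up to a diagonal matrix and an error of size $e^{O(1+\delta(a,b))}$. Along a walk of length $n$, the diagonal matrix has only polynomially many possible orders of magnitude. Conditioning on them costs $O(\log n)$, and discreteness bounds the number of remaining choices. This is a finite-time, quantitative form of Kaimanovich's strip criterion \cite{Kai00}. The logarithmic cost of recording commuting linear parts is also used in the disintegrations of self-similar and diagonal self-affine measures in \cite{SSS,Feng}. For algebraic Bernoulli convolutions, the rate $H_n-nh=O(\log n)$ is due to Akiyama, Feng, Kempton and Persson \cite{AFKP}.

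It remains to estimate $\delta_n$, uniformly in $p$. For reducible groups, different diagonal blocks can have the same Lyapunov exponent, and $\delta_n$ can then have order $\sqrt n$. We show that it is never larger, and that for triangular groups it is logarithmic away from $\cR$.

\subsection{Structure of the article}
Section~\ref{sec:prelim} contains notation, elementary lemmas and the quoted results on random matrices. Section~\ref{sec:deriv} estimates derivatives of entropies. Theorem~\ref{thm:key} is proved in Section~\ref{sec:count}, and $\delta_n$ is bounded in Section~\ref{sec:norms}. Theorems \ref{thm:main} and \ref{thm:tri} are proved in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
Logarithms are natural. Probabilities, expectations and $L^q$ norms refer to the law $\PP=\PP_p$ of the walk. Derivatives in $p$ are taken within the affine hull of $\Delta$. The letters $C$ and $c$ denote positive constants, which may change from line to line and never depend on $n$.

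Let $K$ be a local field. We give $K^d$ the Euclidean or Hermitian norm if $K$ is Archimedean, and the maximum norm otherwise. Exterior powers are normed in the same way through their standard bases, and matrices carry the operator norm. Let $\mathrm{U}\subset\GL_d(K)$ be the group of linear isometries. It acts isometrically on each exterior power, so all minors of its elements have absolute value at most $1$.

\subsection{The setup}
We fix $F$, $S$ and $V$ as in the introduction, and let $\Gamma$ be the group generated by $S$. The entries of elements of $\Gamma$ lie in the ring of $V$-integers, which is a discrete subgroup of $\prod_{v\in V}F_v$. The Haar measure of a large ball in $F_v$ is at most a fixed power of its radius. Comparing volumes, we obtain
\begin{equation}\label{eq:ball}
\#\{\gamma\in\Gamma\colon\norm{\gamma}_v\le e^t\text{ for all }v\in V\}\le e^{C(1+t)}\qquad\text{for }t\ge0.
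\end{equation}

\subsection{Information and counting}
For random variables $X,Y$ with finitely many values, let $\iota(X\mid Y)$ be $-\log\PP(X=x\mid Y=y)$ evaluated at $(x,y)=(X,Y)$. We write $\iota(X)$ if $Y$ is constant. Thus $J_n=\iota(Z_n\mid Z_{2n})$.

\begin{lemma}\label{lem:info}
Let $\tau=\tau(X,Y)\ge0$ and $A,B\ge0$. Suppose that for each $y$ and each integer $t\ge1$, at most $e^{A+Bt}$ values $x$ satisfy $\PP(X=x,Y=y)>0$ and $\tau(x,y)\le t$. Then
\[
\Ltwo{\iota(X\mid Y)}\le A+(B+1)(\Ltwo{\tau}+1)+2.
\]
\end{lemma}

\begin{proof}
Put $\tau'=\lfloor\tau\rfloor+1$ and $R=\iota(X\mid Y)-A-(B+1)\tau'$. Let $z\ge0$. Given $Y=y$, the event $\{\tau'=t,\ R>z\}$ involves at most $e^{A+Bt}$ values of $X$, each of conditional probability at most $e^{-A-(B+1)t-z}$. Summing over $t\ge1$ gives $\PP(R>z)\le e^{-z}$. Hence $\Ltwo{\max\{R,0\}}\le2$.
\end{proof}

\subsection{Products of matrices}
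The following standard expansion controls a block triangular product by its diagonal blocks.

\begin{lemma}\label{lem:block}
Let $\gamma_1,\ldots,\gamma_n\in\GL_m(K)$ be block upper triangular with the same $r$ block sizes. Let $B,M\ge0$ and $\lambda\in\R$. Suppose that $\norm{\gamma_i}\le e^B$ for all $i$, and that each diagonal block of $\gamma_{i+1}\cdots\gamma_j$ has norm at most $e^{(j-i)\lambda+M}$ for $0\le i\le j\le n$. Then
\[
\log\norm{\gamma_1\cdots\gamma_n}\le n\lambda+r\bigl(M+B+|\lambda|+\log(n+2)\bigr).
\]
\end{lemma}

\begin{proof}
Let $\pi_1,\ldots,\pi_r$ be the coordinate projections onto the blocks. The product is the sum of $\pi_{\alpha_0}\gamma_1\pi_{\alpha_1}\cdots\gamma_n\pi_{\alpha_n}$ over $\alpha_0\le\cdots\le\alpha_n$. There are at most $(n+2)^r$ such sequences. One with $l$ strict increases has $l\le r-1$ and contributes a term of norm at most $e^{lB+(n-l)\lambda+(l+1)M}$.
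\end{proof}

Let $W$ be a finite-dimensional normed space over $K$. A semigroup $\Lambda\subset\GL(W)$ is \emph{strongly irreducible} if it preserves no finite union of proper nonzero subspaces. It is \emph{proximal} if one of its elements has a simple eigenvalue larger in absolute value than all the others. We use two facts from the theory of random matrix products, in the form given by Benoist and Quint \cite[Lemmas 4.36 and 14.11]{BQ}.

\begin{theorem}\label{thm:BQ}
Let $\Lambda\subset\GL(W)$ be a strongly irreducible semigroup.
\begin{enumerate}
\item[(i)] There are $r\ge1$ and a subquotient $W'$ of the representation $\wedge^rW$, on which $\Lambda$ is strongly irreducible and proximal, such that $\log\norm{\gamma}_{W'}-r\log\norm{\gamma}_W$ is bounded for $\gamma\in\Lambda$.
\item[(ii)] Suppose that $\Lambda$ is also proximal. Let $\nu$ be a probability measure whose support generates the same closed semigroup as $\Lambda$, with $\int\max\{\norm{\gamma},\norm{\gamma^{-1}}\}^{\alpha}\,d\nu<\infty$ for some $\alpha>0$. Then there are $C,c>0$ such that for all $\ell\ge1$ and all nonzero $x\in W$ and $f\in W^*$,
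\[
\nu^{*\ell}\bigl\{\gamma\colon|f(\gamma x)|\le e^{-\ell}\norm{f}\norm{\gamma x}\bigr\}\le Ce^{-c\ell}.
\]
\end{enumerate}
\end{theorem}

\section{Derivatives of entropy}\label{sec:deriv}

The estimates in this section hold for a finite subset of any group.

\begin{proposition}\label{prop:deriv}
For $\kappa>0$ there is $C>0$ such that for all $p\in\Delta_\kappa$ and $n\ge1$,
\[
|\nabla H_n|\le C\sqrt n\,\Ltwo{\iota(Z_n)},\qquad|\nabla D_n|\le C\sqrt n\,\Ltwo{J_n},\qquad\norm{\nabla^2D_n}\le Cn(1+\Ltwo{J_n}).
\]
\end{proposition}

\begin{proof}
Fix a unit vector $w\in\R^S$ with $\sum_sw_s=0$, and let $\partial$ be the derivative in direction $w$. For $N\ge1$ put
\[
\xi_i=\frac{w_{g_i}}{p_{g_i}},\qquad\Xi=\sum_{i\le N}\xi_i,\qquad\Xi'=2\sum_{i<j\le N}\xi_i\xi_j.
\]
The $\xi_i$ are independent, centered and bounded by $1/\kappa$. By orthogonality, $\Ltwo{\Xi}\le C\sqrt N$ and $\Ltwo{\Xi'}\le CN$. The probability $P$ of a word of length $N$ satisfies $\partial P=\Xi P$ and $\partial^2P=\Xi'P$.

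Let $Y$ be a function of $g_1,\ldots,g_N$, with law $(q_y)$ and entropy $H(Y)$. Then $\partial q_y=q_y\E(\Xi\mid Y=y)$ and $\partial^2q_y=q_y\E(\Xi'\mid Y=y)$. Since $\sum_y\partial q_y=0$,
\begin{align*}
\partial H(Y)&=-\sum_y\partial q_y\log q_y=\E\bigl(\Xi\,\iota(Y)\bigr),\\
\partial^2H(Y)&=-\sum_y\partial^2q_y\log q_y-\sum_y\frac{(\partial q_y)^2}{q_y}=\E\bigl(\Xi'\,\iota(Y)\bigr)-\Ltwo{\E(\Xi\mid Y)}^2.
\end{align*}
Taking $N=n$ and $Y=Z_n$ gives the first bound, by the Cauchy--Schwarz inequality.

Now take $N=2n$. We have $D_n=H(Z_n,Z_{2n})-H(Z_{2n})$ and $J_n=\iota(Z_n,Z_{2n})-\iota(Z_{2n})$. Subtracting the formulas for these two choices of $Y$ yields
\[
\partial D_n=\E(\Xi J_n),\qquad\bigl|\partial^2D_n-\E(\Xi'J_n)\bigr|\le\Ltwo{\Xi}^2.
\]
The other two bounds follow.
\end{proof}

\section{Counting factorizations}\label{sec:count}

In this section we prove Theorem~\ref{thm:key}, by way of the following deterministic estimate. Here $S^n$ is the set of products of $n$ elements of $S$.

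\begin{proposition}\label{prop:count}
There is $C>0$ such that for all $g\in\Gamma$, $n\ge1$ and $t\ge0$,
\[
\#\{a\in S^n\colon\delta(a,a^{-1}g)\le t\}\le(2n)^Ce^{C(1+t)}.
\]
\end{proposition}

We begin with one place.

\begin{lemma}\label{lem:flat}
Let $K$ be a local field and $g\in\GL_d(K)$. There is $u_g\in\mathrm{U}$ with the following property. If $g=ab$, $t\ge0$ and
\[
\norm{\wedge^jg}\ge e^{-t}\norm{\wedge^ja}\norm{\wedge^jb}\qquad\text{for }1\le j\le d,
\]
then $a=u_gDE$, where $D$ is diagonal and $\norm{E^{\pm1}}\le C_de^{dt}$.
\end{lemma}

\begin{proof}
Let $\det_j$ denote the leading principal $j\times j$ minor. By the Cartan decomposition, $g=u_gxu'_g$ with $u_g,u'_g\in\mathrm{U}$ and $x$ diagonal, its entries nonincreasing in absolute value. Then $|\det_jx|=\norm{\wedge^jg}$.

By the Iwasawa decomposition, $u_g^{-1}a=Au$ and $b(u'_g)^{-1}=u'B$, where $u,u'\in\mathrm{U}$, the matrix $A$ is lower triangular, and $B$ is upper triangular. Put $w=uu'\in\mathrm{U}$. From $x=AwB$ we get $\det_jx=\det_jA\cdot\det_jw\cdot\det_jB$. Since $|\det_jA|\le\norm{\wedge^ja}$ and $|\det_jB|\le\norm{\wedge^jb}$, the hypothesis gives
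\begin{equation}\label{eq:minor}
|\det\nolimits_jw|\ge e^{-t}\qquad\text{for }1\le j\le d.
\end{equation}

Write $A=DN^{-1}$ with $D$ diagonal and $N$ unipotent lower triangular. Then $w=N\cdot D^{-1}xB^{-1}$, and the second factor is upper triangular. Hence, for $i>j$, the minor of $w$ with rows $1,\ldots,j-1,i$ and columns $1,\ldots,j$ equals $N_{ij}\det_jw$. This minor has absolute value at most $1$, so $|N_{ij}|\le e^t$ by \eqref{eq:minor}. As $N^{-1}=\sum_{i<d}(I-N)^i$, it follows that $\norm{N^{\pm1}}\le C_de^{dt}$. Take $E=N^{-1}u$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
For each $a$ being counted and each $v\in V$, choose a decomposition $a=u_{g,v}D_vE_v$ over $F_v$ as in Lemma~\ref{lem:flat}. Since $\norm{a^{\pm1}}_v\le e^{Cn}$, we have $\norm{D_v^{\pm1}}_v\le e^{C(n+t)}$. Call the list of integers
\[
\bigl\lfloor\log|(D_v)_{ii}|_v\bigr\rfloor,\qquad v\in V,\ 1\le i\le d,
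\]
the \emph{type} of $a$. There are at most $(C(n+t))^{d|V|}$ types. If $a$ and $a'$ have the same type, then for every $v\in V$,
\[
\norm{a^{-1}a'}_v=\norm{E_v^{-1}D_v^{-1}D'_vE'_v}_v\le Ce^{2dt}.
\]
By \eqref{eq:ball}, each type is shared by at most $e^{C(1+t)}$ elements. Multiplying the two bounds proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
By Proposition~\ref{prop:count}, Lemma~\ref{lem:info} applies to $X=Z_n$, $Y=Z_{2n}$ and $\tau=\delta_n$, with $A=C\log(2n)$ and $B=C$.
\end{proof}

\section{Fluctuations of norms}\label{sec:norms}

This section contains two estimates. The first holds for every representation. What matters for us is that it needs no irreducibility and is uniform in $p$.

\begin{proposition}\label{prop:general}
Let $K$ be a local field, $\rho\colon\Gamma\to\GL_m(K)$ a representation, and $\kappa>0$. There are $C>0$ and numbers $\lambda_\rho(p)$ such that for all $p\in\Delta_\kappa$ and $n\ge1$,
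\[
\bigl\lVert\log\norm{\rho(Z_n)}-n\lambda_\rho(p)\bigr\rVert_{L^2}\le C\sqrt n.
\]
\end{proposition}

For the second, in the setting of Definition~\ref{def:res}, let $\eps(p)$ be the minimum of $1$ and the numbers $|\bar\phi(p)|$, $\phi\in\cF$.

\begin{proposition}\label{prop:tri}
Suppose that $S$ is upper triangular. There is $C>0$ such that for all $p\in\Delta\setminus\cR$ and $n\ge1$, with $\eps=\eps(p)$,
\[
\Ltwo{\delta_n}\le C\bigl(\log(2n)+\eps^{-1}\log(2+n\eps^2)\bigr).
\]
\end{proposition}

\subsection{An induced walk}
Fix $\rho$ and $\kappa$. Until the end of the proof of Proposition~\ref{prop:general}, all constants are uniform over $p\in\Delta_\kappa$.

Let $G$ be the Zariski closure in $\GL_m(K)$ of the semigroup generated by $\rho(S)$. It is a group. Let $G^\circ$ be its identity component, and let $\Lambda$ be the intersection of that semigroup with $G^\circ$. Since $G^\circ$ is open in $G$, the semigroup $\Lambda$ is Zariski dense in $G^\circ$.

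After a change of basis, which alters norms by bounded factors, $G^\circ$ is block upper triangular with irreducible diagonal blocks. On each block $\Lambda$ is strongly irreducible. Indeed, a finite union of subspaces preserved by $\Lambda$ is preserved by $G^\circ$, which by connectedness preserves each maximal member of the union.

Let $0=T_0<T_1<\cdots$ be the times $n$ at which $\rho(Z_n)\in G^\circ$, and put $\eta_j=\rho(Z_{T_{j-1},T_j})$. The pairs $(\eta_j,T_j-T_{j-1})$ are independent and identically distributed, and the possible values of $\eta_1$ generate $\Lambda$. From any element of the finite group $G/G^\circ$, a word of bounded length in $S$ leads to the identity. Hence $\E e^{cT_1}\le C$, and so there is $C_1$ with
\begin{equation}\label{eq:T}
\PP(T_\ell>C_1\ell)\le e^{-\ell}\qquad\text{for }\ell\ge1.
\end{equation}

\subsection{A strongly irreducible block}
Fix a diagonal block $W$, and set $A_{i,j}=\log\norm{\eta_{i+1}\cdots\eta_j}_W$.

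\begin{lemma}\label{lem:defect}
For $0\le i\le j$ we have $\Lfour{A_{0,i}+A_{i,j}-A_{0,j}}\le C$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:BQ}(i), we may replace $W$ by a representation on which $\Lambda$ is also proximal. We still have $\log\norm{\eta_1^{\pm1}}_W\le CT_1$. We claim that for $\ell\ge1$ and nonzero $x\in W$, $f\in W^*$,
\begin{equation}\label{eq:angle}
\PP_p\bigl(|f(\eta_1\cdots\eta_\ell x)|\le e^{-\ell}\norm{f}\norm{\eta_1\cdots\eta_\ell x}\bigr)\le Ce^{-c\ell}.
\end{equation}
For one fixed $p^0\in\Delta_\kappa$ this is Theorem~\ref{thm:BQ}(ii), with some exponent $c_0>0$. Call the event $\mathcal{E}$. Its intersection with $\{T_\ell\le C_1\ell\}$ is a disjoint union of cylinders of length at most $C_1\ell$. So by \eqref{eq:T},
\[
\PP_p(\mathcal{E})\le e^{-\ell}+\beta^{C_1\ell}\,\PP_{p^0}(\mathcal{E}),\qquad\text{where }\beta=\max_sp_s/p^0_s.
\]
This proves \eqref{eq:angle} in the neighbourhood of $p^0$ where $\beta^{C_1}<e^{c_0/2}$. The claim follows by compactness of $\Delta_\kappa$.

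Let $a=\eta_1\cdots\eta_i$ and $b=\eta_{i+1}\cdots\eta_j$, acting on $W$, and put $R=\log(\norm{a}\norm{b}/\norm{ab})\ge0$. Fix bases of $W$ and $W^*$. For some basis vectors $x$ and $f$ we have $\norm{bx}\ge c\norm{b}$ and $\norm{f\circ a}\ge c\norm{a}$. Consequently
\[
R\le C+\max_{f,x}\log\frac{\norm{f\circ a}\norm{bx}}{|f(abx)|},
\]
where the maximum is over basis vectors.

If $\ell\le j-i$, condition on $a$ and on $\eta_{i+\ell+1},\ldots,\eta_j$. Applying \eqref{eq:angle} to the functional $f\circ a$ and the vector $\eta_{i+\ell+1}\cdots\eta_jx$ gives $\PP(R>C+\ell)\le Ce^{-c\ell}$. If $\ell>j-i$, then
\[
R\le\log\norm{b}+\log\norm{b^{-1}}\le C(T_{i+\ell}-T_i),
\]
and \eqref{eq:T} applies. Thus $\PP(R>C\ell)\le Ce^{-c\ell}$ for all $\ell\ge1$, which proves the lemma.
\end{proof}

The passage from this bound to moments uses the classical dyadic argument for nearly additive sequences; compare \cite{Ham,MS}.

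\begin{lemma}\label{lem:moment}
There is $\lambda_W=\lambda_W(p)$, with $|\lambda_W|\le C$, such that for $n\ge1$ the variables
\[
A_{0,n}-n\lambda_W\qquad\text{and}\qquad M_W:=\max_{0\le i\le j\le n}\bigl(A_{i,j}-(j-i)\lambda_W\bigr)
\]
have $L^4$ norm at most $C\sqrt n$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:defect}, the means $a_n=\E A_{0,n}$ satisfy $0\le a_i+a_j-a_{i+j}\le C$. Hence $\lambda_W=\lim a_n/n$ exists and $|a_n-n\lambda_W|\le C$. In particular $|\lambda_W|\le C$.

Cut $[0,n]$ at the multiples of $2^k$, and let $\sigma_k$ be the sum of $A_{i,j}$ over the resulting intervals $[i,j]$. Then $\sigma_0$ is a sum of $n$ independent variables, and $\sigma_k=A_{0,n}$ once $2^k\ge n$. Moreover, $\sigma_k-\sigma_{k+1}$ is a sum of at most $n2^{-k}$ independent variables of the kind bounded in Lemma~\ref{lem:defect}. A sum of $N$ independent centered variables, bounded in $L^4$, has $L^4$ norm $O(\sqrt N)$. Therefore
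\[
\Lfour{A_{0,n}-a_n}\le C\sqrt n+C\sum_{k\ge0}\sqrt{n2^{-k}}\le C\sqrt n.
\]

Every interval $[i,j]\subset[0,n]$ splits into dyadic intervals, with at most two of each length. By subadditivity of $A$ and the bound just proved,
\[
\Lfour{M_W}\le2\sum_{2^k\le n}\Bigl\lVert\max_{1\le l\le n2^{-k}}\bigl|A_{(l-1)2^k,\,l2^k}-2^k\lambda_W\bigr|\Bigr\rVert_{L^4}\le C\sum_{2^k\le n}(n2^{-k})^{1/4}2^{k/2}\le C\sqrt n.\qedhere
\]
\end{proof}

\subsection{Proof of Propositions \ref{prop:general} and \ref{prop:tri}}

\begin{proof}[Proof of Proposition~\ref{prop:general}]
Put $\lambda=\max_W\lambda_W$ and $M=\max_WM_W$, where $W$ runs over the diagonal blocks. Let $T^*=\max_{j\le n+1}(T_j-T_{j-1})$, so that $\Lfour{T^*}\le Cn^{1/4}$. For $j\le n$, Lemma~\ref{lem:block} gives
\[
\log\norm{\eta_1\cdots\eta_j}\le j\lambda+C\bigl(M+T^*+\log(2n)\bigr).
\]
In the other direction, use a block with $\lambda_W=\lambda$:
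\[
\log\norm{\eta_1\cdots\eta_j}\ge A_{0,j}\ge A_{0,n}-A_{j,n}\ge j\lambda-|A_{0,n}-n\lambda|-M.
\]
By Lemma~\ref{lem:moment}, the variable $M'=\max_{j\le n}\bigl|\log\norm{\eta_1\cdots\eta_j}-j\lambda\bigr|$ satisfies $\Ltwo{M'}\le C\sqrt n$.

Let $\tau=\E T_1\ge1$. By Doob's inequality, $M''=\max_{j\le n}|T_j-j\tau|$ also satisfies $\Ltwo{M''}\le C\sqrt n$. Let $j$ be the last index with $T_j\le n$. Then $j\le n$ and $n-T_j\le T^*$, so $|j-n/\tau|\le M''+T^*$. Hence
\[
\bigl|\log\norm{\rho(Z_n)}-n\lambda/\tau\bigr|\le M'+C(M''+T^*).
\]
The proposition holds with $\lambda_\rho(p)=\lambda/\tau$.
\end{proof}

For the triangular case we need one estimate for walks on the line.

\begin{lemma}\label{lem:walk}
Let $(\Sigma_j)$ be a random walk on $\R$ whose steps are bounded by $B\ge1$ in absolute value and have mean at most $-\eps$, where $0<\eps\le1$. Then $M=\max_{0\le i\le j\le n}(\Sigma_j-\Sigma_i)$ satisfies $\Ltwo{M}\le C_B\,\eps^{-1}\log(2+n\eps^2)$.
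\end{lemma}

\begin{proof}
Let $N=\lceil\eps^{-2}\rceil$, let $m\in[0,n]$ be a multiple of $N$, and put $\widetilde\Sigma_j=\Sigma_j-\E\Sigma_j$. Consider
\[
\sup_{j\ge m}(\Sigma_j-\Sigma_m),\qquad\max_{i\le m}(\Sigma_m-\Sigma_i),\qquad\max_{m\le j\le m+N}|\widetilde\Sigma_j-\widetilde\Sigma_m|.
\]
Hoeffding's lemma gives $\E e^{\eps\Sigma_1/B^2}\le1$ and $\E e^{\pm\eps\widetilde\Sigma_N}\le e^{B^2}$. By the maximal inequalities for nonnegative supermartingales and submartingales, each of the three variables exceeds $x/\eps$ with probability at most $2e^{B^2}e^{-x/B^2}$.

If $[i,j]$ contains a multiple $m$ of $N$, then $\Sigma_j-\Sigma_i$ is at most the sum of the first two variables. Otherwise $[i,j]\subset[m,m+N]$ for some such $m$, and $\Sigma_j-\Sigma_i$ is at most twice the third, because the drift is negative. There are at most $1+n\eps^2$ choices of $m$. Hence $\PP(M>2x/\eps)\le C_B(1+n\eps^2)e^{-x/B^2}$, and the lemma follows by integration.
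\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tri}]
Fix $v\in V$ and $1\le j\le d$. In the lexicographically ordered standard basis, $\wedge^jg$ is upper triangular for $g\in\Gamma$, with diagonal entries $\chi_I(g)=\prod_{i\in I}\chi_i(g)$, $|I|=j$. Choose $I$ maximizing $\bar\phi_{v,I}(p)$. For every $I'$ of size $j$, the homomorphism $\phi_{v,I'}-\phi_{v,I}$ either vanishes on $\Gamma$ or has drift at most $-\eps$.

Apply Lemma~\ref{lem:block} with $\lambda=0$ to the matrices $\chi_I(g_i)^{-1}\wedge^jg_i$. This gives
\[
0\le\log\norm{\wedge^jZ_n}_v-\phi_{v,I}(Z_n)\le C\Bigl(\log(2n)+\max_{I'}\max_{0\le i\le l\le n}(\phi_{v,I'}-\phi_{v,I})(Z_{i,l})\Bigr).
\]
Lemma~\ref{lem:walk} bounds the right side in $L^2$ by the required quantity. The same holds for $Z_{n,2n}$ and $Z_{2n}$. Since $\phi_{v,I}$ is a homomorphism, it cancels in \eqref{eq:delta}. Summing over $v$ and $j$ completes the proof.
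\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:tri}}\label{sec:proofs}

Set $u_k=2^{-k-1}D_{2^k}$ and $b_k(p)=1+\Ltwo{J_{2^k}}$. By \eqref{eq:tele},
\begin{equation}\label{eq:series}
h=2^{-l}H_{2^l}-\sum_{k\ge l}u_k\qquad\text{for every }l\ge0.
\end{equation}
Since $D_n=\E J_n$, Proposition~\ref{prop:deriv} shows that on $\Delta_\kappa$,
\begin{equation}\label{eq:uk}
|u_k|\le C2^{-k}b_k,\qquad|\nabla u_k|\le C2^{-k/2}b_k,\qquad\norm{\nabla^2u_k}\le Cb_k.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:general} to each exterior power at each $v\in V$. The linear terms cancel in \eqref{eq:delta}, so $\Ltwo{\delta_n}\le C\sqrt n$ on $\Delta_\kappa$. By Theorem~\ref{thm:key}, $D_n\le\Ltwo{J_n}\le C\sqrt n$. Inserting this in \eqref{eq:tele} gives \eqref{eq:rate}.

We now have $b_k\le C2^{k/2}$ on the convex set $\Delta_\kappa$. With $x=|p-q|$, it follows from \eqref{eq:uk} that
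\begin{align*}
\bigl|u_k(p)+u_k(q)-2u_k(\tfrac{p+q}{2})\bigr|&\le C\min\{2^{-k/2},\,2^{k/2}x^2\},\\
|u_k(p)-u_k(q)|&\le C\min\{2^{-k/2},\,x\}.
\end{align*}
Sum over $k\ge0$, splitting at $2^{-k/2}=x$. The sums are $O(x)$ and $O(xL(x))$ respectively. Since $H_1$ is smooth on $\Delta$, \eqref{eq:series} with $l=0$ yields \eqref{eq:zyg} and \eqref{eq:loglip}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tri}]
For $p\notin\cR$ and $\eps=\eps(p)$, Theorem~\ref{thm:key} and Proposition~\ref{prop:tri} give
\begin{equation}\label{eq:Jtri}
\Ltwo{J_n}\le C\bigl(\log(2n)+\eps^{-1}\log(2+n\eps^2)\bigr).
\end{equation}

(i) On $Q$ the function $\eps$ is bounded below. Hence $D_n\le C\log(2n)$, and \eqref{eq:tele} gives the bound for $H_n-nh$. Also $b_k\le C(k+1)$, so $\sum_k\nabla u_k$ converges uniformly on $Q$ by \eqref{eq:uk}. Thus $h$ is continuously differentiable on $\Delta\setminus\cR$, and \eqref{eq:series} may be differentiated there term by term. With $x=|p-q|$,
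\[
|\nabla h(p)-\nabla h(q)|\le Cx+C\sum_{k\ge0}(k+1)\min\{2^{-k/2},\,x\}\le CxL(x)^2.
\]

(ii) If $\cF$ is empty, then so is $\cR$, and (i) applies. Otherwise, let $\phi\ne0$ be a homomorphism of which every $\log|\chi_i|_v$ is a multiple. Then $\cR=\{\bar\phi=0\}$ and $|\bar\phi(p)|\le C\eps(p)$.

Fix $p\in\Delta_{\kappa/2}\setminus\cR$, and choose $N=2^l$ with $\eps^{-2}\le N<2\eps^{-2}$. By \eqref{eq:uk} and \eqref{eq:Jtri},
\[
\sum_{k\ge l}|\nabla u_k(p)|\le C\sum_{k\ge l}2^{-k/2}\bigl(k+1+2^{l/2}(k-l+1)\bigr)\le C.
\]
It remains to bound $\nabla H_N/N$. Let $\tau=\max_{v\in V}\max\{0,\log\norm{Z_N}_v\}$. Lemma~\ref{lem:block} with $\lambda=0$ gives
\[
\tau\le C\Bigl(\log(2N)+\max_{i\le N}|\phi(Z_i)|\Bigr).
\]
By Doob's inequality, $\Ltwo{\tau}\le C(\sqrt N+N|\bar\phi(p)|)\le C\sqrt N$. Now \eqref{eq:ball} and Lemma~\ref{lem:info}, with $X=Z_N$ and $Y$ constant, show that $\Ltwo{\iota(Z_N)}\le C\sqrt N$. Hence $|\nabla H_N(p)|\le CN$ by Proposition~\ref{prop:deriv}.

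By \eqref{eq:series}, $\nabla h$ is bounded on $\Delta_{\kappa/2}\setminus\cR$. A segment not contained in $\cR$ meets it in at most one point, and $h$ is continuous by Theorem~\ref{thm:main}. So $h$ is uniformly Lipschitz along all such segments in $\Delta_{\kappa/2}$. Every segment in $\Delta_\kappa$ is a limit of these, which completes the proof.
\end{proof}

\end{document}
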